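\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calP{\mathscr{P}}
\def\calH{\mathscr{H}}
\def\calI{\mathscr{I}}
\def\calD{\mathscr{D}}
\def\lk{\mathrm{lk}}
\def\ind{\mathrm{ind}}
\def\Fix{\mathrm{Fix}}
\def\ve{\varepsilon}
\def\vp{\varphi}

\begin{document}

\title[Linking numbers of closed trajectories]{Linking numbers of closed Morse trajectories determine hyperbolic fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count tuples of closed trajectories of a circle-valued Morse function without critical points on the complement of a fibered knot, recording their pairwise linking numbers. We prove that the resulting Laurent polynomials distinguish all hyperbolic fibered knots in integral homology 3-spheres, up to the orientation of the knot. Their Taylor coefficients are rational finite type invariants of fibered knots. The main step is a rigidity theorem: a pseudo-Anosov open book in a rational homology sphere is determined, together with the ambient manifold, by the periods and the linking numbers of its closed orbits.
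\end{abstract}
\maketitle

\section{\bf Introduction}

K.~Fukaya showed in \cite{Fu} how to obtain perturbative invariants of a 3-manifold by counting graphs whose edges are gradient trajectories. T.~Watanabe carried this out for closed manifolds with $b_1=1$ in \cite{Wa1}, and studied an analogue for surface bundles in \cite{Wa2}. These constructions run parallel to the equivariant invariants of Garoufalidis--Kricker, Ohtsuki and Lescop (\cite{GK,Oh,Les}). The basic question about all such invariants is whether they are strong enough to determine the manifold or the knot.

On the complement of a fibered knot one can use a circle-valued function without critical points, and the simplest flow-graphs are then the closed orbits. Their signed count is equivalent to the Alexander polynomial (see \cite{HL}). Birman and Williams began the study of the links that they form (\cite{BW}). Following Chauhan, Ekholm and Longhi \cite{CEL}, Park recently counted collections of closed orbits weighted by their \emph{total} linking number. He proved that for braid-homogeneous knots this count encodes the colored Jones polynomials (\cite{Pa}).

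In this paper, we record the linking number of \emph{each pair} of orbits separately, and we prove that this is enough to recover the knot. We define Laurent polynomials $\Phi_K(n_1,\ldots,n_r)$ for a fibered knot $K$ in an integral homology sphere. Two hyperbolic fibered knots with the same polynomials are equivalent up to reversal (Theorem~\ref{thm:complete}). The Taylor coefficients of $\Phi_K$ are of finite type with respect to Torelli surgeries along fibers. Hence rational finite type invariants of fibered knots separate unoriented hyperbolic fibered knots.

The proof rests on a rigidity theorem for pseudo-Anosov open books (Theorem~\ref{thm:rigid}), which also applies to all transitive pseudo-Anosov flows on rational homology spheres (Corollary~\ref{cor:flow}). The closest earlier results that we know are the following. Simon proved that a modular knot is determined, up to inversion, by its linking numbers with the other modular knots (\cite{Si}). Barthelm\'e, Frankel and Mann essentially classified transitive pseudo-Anosov flows on a given manifold by the free homotopy classes of their orbits (\cite{BFM}). Liu used periodic orbits to determine hyperbolic manifolds up to finite ambiguity from finite quotients of $\pi_1$ (\cite{Liu}). In Theorem~\ref{thm:rigid} neither the manifold nor its fundamental group is given. If closed orbits are regarded as primes (\cite{Mc}), the theorem corresponds to the reconstruction of a global field from its reciprocity map (\cite{CLMS}).

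We borrow several ideas. Lefschetz numbers of configuration spaces were applied to periodic orbits by Jiang and Zheng \cite{JZ}. Recovering a graph by counting maps into it goes back to Lov\'asz \cite{Lo}. The quadrilaterals in \S\ref{ss:quad} are those of Fried \cite{Fr2}. Asymptotics along homoclinic orbits are a familiar tool in marked length spectrum rigidity (e.g., \cite{BDKL}).

We do not know whether the Taylor coefficients of $\Phi_K$ factor through the invariants of \cite{Wa1,GK,Oh,Les}, and we do not claim that those invariants are complete. Theorem~\ref{thm:complete} shows that such a factorization would suffice for hyperbolic fibered knots.

\section{\bf Preliminaries}

\subsection{Pseudo-Anosov open books}

Let $Y$ be an oriented rational homology 3-sphere. An \emph{open book} is a nonempty link $L\subset Y$ with a fibration of its exterior over $S^1$, such that the fibers are connected and none of their boundary curves is a meridian. We write the open fiber as $S\setminus B$, where $S$ is a closed oriented surface and $B$ is finite. The open book is \emph{pseudo-Anosov} if its monodromy is represented by a pseudo-Anosov map $\vp:(S,B)\to(S,B)$, with 1-pronged singularities allowed only in $B$. By Thurston's theorem, every hyperbolic fibered knot gives such an open book. To \emph{reverse} an open book is to replace $\vp$ by $\vp^{-1}$ and to reverse the orientation of $S$.

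Let $M$ be the mapping torus of $\vp:S\to S$. We identify a finite invariant subset of $S$ with the corresponding union of closed orbits in $M$, so that $M\setminus B=Y\setminus L$. Let $\calP$ be the set of periodic orbits outside $B$. Each $\gamma\in\calP$ is an oriented knot in $Y$, and we denote its least period by $|\gamma|$. We call $\gamma$ \emph{regular} if its points are not singular. Reversal does not change the linking numbers $\lk(\gamma,\eta)\in\Q$.

Away from the singular points, $S$ has oriented charts $(u,s)$ with transitions $\pm(u,s)+\mathrm{const}$, in which $\vp$ is affine with linear part $\pm\mathrm{diag}(\lambda,\lambda^{-1})$, $\lambda>1$. We normalize the area of $S$ to be 1. We use two standard facts; the second follows from \cite{Bo} and the Markov partitions of \cite{FLP}.
\begin{enumerate}
\item[(P1)] The stable and unstable leaves through a regular periodic point are dense lines that contain no other periodic point.
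\item[(P2)] $\#\Fix(\vp^n)$ is asymptotic to $\lambda^n$, and $\Fix(\vp^n)$ equidistributes with respect to area as $n\to\infty$.
\end{enumerate}

\subsection{Quadrilaterals}\label{ss:quad}

Let $p,z',p',z$ be points in a convex chart disjoint from $B$. Suppose that for some $T,T'>0$,
\begin{equation}\label{eq:quad}
\vp^T[p,z]=[p,z'],\qquad \vp^{T'}[p',z']=[p',z]
\end{equation}
as oriented straight segments. Then $p,p',z$ lie on closed trajectories of lengths $T,T',T+T'$, which we regard as elements of $\Z\calP$. Let $c\in\Z\calP$ be the third minus the first two. Let $w:S\to\Z$ be the winding number of the polygon $pz'p'z$, extended by zero outside the chart.

\begin{Lem}\label{lem:quad}
There is a universal sign $\sigma$ such that, for $\eta\in\calP$ not passing through a vertex,
\[ \lk(c,\eta)=\sigma\sum_{y\in\eta}w(y). \]
Here a point $y$ on the polygon is counted with an integer bounded independently of $\eta$. If the polygon is convex, this integer is $0$ or the value of $w$ in the interior.
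\end{Lem}

\begin{proof}
Put $\kappa=\sum_{0\le j<T}\vp^j[p,z]+\sum_{0\le j<T'}\vp^j[p',z']$. Then $\partial\kappa=c$, and $\vp\kappa-\kappa$ is the polygon. So $\kappa\times[0,1]$ and the 2-chain $w$ in the fiber form, with suitable signs, a 2-chain in $M\setminus B$ bounded by $c$. If $\eta$ misses the two segments, then it misses $\kappa\times[0,1]$ and the formula follows. Otherwise, push the two segments off the finite set $\eta$ by small detours. This changes the polygon only near the points of $\eta$ that lie on it.
\end{proof}

The polygon is a closed set of area zero. Thus (P2) gives
\begin{equation}\label{eq:area}
A(c):=\lim_{n\to\infty}\lambda^{-n}\sum_{|\eta|\text{ divides }n}\lk(c,\eta)=\sigma\cdot(\text{signed area of }pz'p'z),
\end{equation}
where the orbits through the vertices are omitted from the sum.

\begin{Lem}\label{lem:small}
Every nonsingular point $x\in S\setminus B$ lies in the interior of an arbitrarily small parallelogram $pz'p'z$ satisfying \eqref{eq:quad}.
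\end{Lem}

\begin{proof}
Choose periodic points $p=(0,0)$ and $p'=(a,b)$ that are opposite corners of a small coordinate rectangle with $x$ in its interior. Choose $T=T'$ so that $\vp^T$ fixes both points with derivative $\mathrm{diag}(\mu,\mu^{-1})$, $\mu=\lambda^T$. Then $z=(a,\mu b)/(\mu+1)$ and $z'=(\mu a,b)/(\mu+1)$ satisfy \eqref{eq:quad}. As $T\to\infty$, the parallelogram exhausts the open rectangle.
\end{proof}

\subsection{Homoclinic orbits}\label{ss:hom}

Fix a regular orbit $\omega$ of period $k$ and a point $\omega_0\in\omega$. In a small box $U$ centered at $\omega_0$ we have $\vp^k(u,s)=(\Lambda u,\Lambda^{-1}s)$, with $\Lambda=\pm\lambda^k$. Let $W^u,W^s:\R\to S$ be the parametrized leaves extending the two axes. Put
\[ \calH=\{(u,s,\tau)\in\R^\times\times\R^\times\times\Z \mid \vp^\tau W^u(u)=W^s(s)\}. \]
For $\xi=(u,s,\tau)\in\calH$, the orbit $h$ of $W^u(u)$ is homoclinic to $\omega$, and we call $\xi$ a \emph{mark} of $h$. The other marks of $h$ are $(\Lambda^au,\Lambda^bs,\tau-ka-kb)$, $a,b\in\Z$.

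Let $\xi_i=(u_i,s_i,\tau_i)$, $i\in\Z/t$, be marks with $(u_i,0)$ and $(0,s_i)$ in the interior of $U$. For small $x,y$ we have $\vp^{\tau_i}(u_i+x,y)=(e_ix,s_i+y/e_i)$, where $e_i=\pm\lambda^{\tau_i}$. For large integers $m_i$, the linear equations
\begin{equation}\label{eq:close}
\Lambda^{m_i}e_ix_i=u_{i+1}+x_{i+1},\qquad \Lambda^{-m_i}(s_i+y_i/e_i)=y_{i+1}
\end{equation}
have a unique solution, which tends to zero as all $m_i\to\infty$. The points $(u_i+x_i,y_i)$ then lie on a closed trajectory
\[ \delta(\xi_1,\ldots,\xi_t;m_1,\ldots,m_t)\quad\text{of period }\textstyle\sum_i(\tau_i+km_i). \]
It follows $\xi_1$, turns $m_1$ times along $\omega$, follows $\xi_2$, and so on. The cyclic sequence of excursions and waiting times can be read off from the trajectory. So the displayed period is the least one unless this sequence has a rotational symmetry.

We extend the notation to all marks by the following rule. When each $\xi_i$ is changed by $(a_i,b_i)$ as above, $m_i$ is replaced by $m_i+b_i+a_{i+1}$. This preserves the period and the numbers $s_iu_{i+1}\Lambda^{-m_i}$.

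Let $[\xi]$ be the loop in $M$ that goes from $\omega_0$ to $W^u(u)$ along the unstable leaf, follows the flow for time $\tau$, and returns along the stable leaf. Let $Z$ be a finite union of periodic orbits not containing $\omega$. For large $m_i$ we have
\begin{equation}\label{eq:class}
[\delta(\xi_1,\ldots,\xi_t;m_1,\ldots,m_t)]=\sum_i([\xi_i]+m_i[\omega])\quad\text{in }H_1(M\setminus Z).
\end{equation}
Indeed, the surfaces swept out by the two leaves miss $Z$ by (P1), so the right side does not depend on the choice of marks. We may therefore take $U$ disjoint from $Z$, and then the formula is clear.

\begin{Lem}\label{lem:span}
Let $Z$ be as above.
\begin{enumerate}
\item For any function $n_0:\calH\to\Z$, the orbits $\delta(\xi;n)$ with $n\geq n_0(\xi)$ span $H_1(M\setminus Z;\Q)$.
\item Given finitely many nonzero linear forms on $H_1(M\setminus Z;\Q)$, there is an orbit in $\calP$, outside $Z$, on which none of them vanishes.
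\end{enumerate}
\end{Lem}

\begin{proof}
A loop in $S\setminus Z$ is homotopic to a staircase of horizontal and vertical segments avoiding the singular points. By (P1), a small perturbation puts these segments on $W^u(\R)$ and $W^s(\R)$. The loop is then homologous to an alternating sum of loops $[\xi]$ with $\tau=0$. Hence $[\omega]$ and finitely many $[\xi_1],\ldots,[\xi_t]$ span $H_1(M\setminus Z;\Q)$, and (1) follows from \eqref{eq:class}.

For (2), we may assume that the $\xi_i$ belong to distinct homoclinic orbits. Choose positive integers $d_i$ such that each given form that vanishes on $[\omega]$ is nonzero on $\sum d_i[\xi_i]$. A trajectory that uses each $\xi_i$ exactly $d_i$ times, with distinct and sufficiently large waiting times, has the required property.
\end{proof}

\section{\bf Counting closed orbits with their linking numbers}

\subsection{The space of configurations}

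Let $K$ be an oriented fibered knot in an oriented integral homology sphere $Y$. Here $B$ is a single point $*$. We represent the monodromy by any diffeomorphism $f$ of $(S,*)$.

For a tuple $\vec n=(n_1,\ldots,n_r)$ of positive integers, let $X$ be the space of configurations of distinct points $x_{i,a}\in S\setminus\{*\}$, where $1\le i\le r$ and $a\in\Z/n_i$. Define $F:X\to X$ by $F(x)_{i,a}=f(x_{i,a-1})$. A fixed point of $F$ is an $r$-tuple of distinct based periodic orbits of least periods $n_1,\ldots,n_r$.

Let $\overline X$ be the Fulton--MacPherson compactification of $X$, with $*$ treated as one more point of the configuration (\cite{AS}). It is a compact manifold with corners with interior $X$. A boundary point records, among other things, the direction between any two points that have collided. The map $F$ extends to $\overline X$, and it acts on these directions by $df$.

\subsection{The invariant $\Phi_K$}

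The mapping torus of $F$ is a bundle over $S^1$ with fiber $\overline X$. A section can be pushed into the interior. It then describes an ordered link of $r$ closed braids in $Y\setminus K$, whose linking numbers $\lk_{ij}$ depend only on the homotopy class of the section. Fixed points of $F$ give sections, and a fixed point class consists of the fixed points whose sections lie in one homotopy class. We define
\[ \Phi_K(\vec n)=\sum_{\mathfrak f}\ind(\mathfrak f)\prod_{i<j}q_{ij}^{\lk_{ij}(\mathfrak f)}\ \in\Z[q_{ij}^{\pm1}], \]
where $\mathfrak f$ runs over the fixed point classes of $F$ on $\overline X$ and $\ind$ is the fixed point index.

This is a specialization of the Reidemeister trace of $F$. That trace is invariant under homotopy and conjugation, and it equals the alternating sum of the traces of $F$ on the cellular chains of the universal cover (see \cite{Ji}). Since the fibration of $Y\setminus K$ is unique up to isotopy, $\Phi_K(\vec n)$ is an invariant of $(Y,K)$.

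\subsection{The finite type property}

Let $\Sigma$ be the compact fiber and let $\calI$ be its Torelli group. If $\phi$ is the monodromy of a fibered knot in an integral homology sphere, that is, if $\det(1-\phi_*)=\pm1$, then so is $\phi\psi$ for every $\psi\in\calI$. We say that a $\Q$-valued function on a group is \emph{polynomial of degree $\le d$} if it kills the $(d+1)$-st power of the augmentation ideal. In analogy with \cite{GL}, an invariant $v$ of fibered knots with fiber $\Sigma$ is of \emph{finite type} if there is $d$ such that $\psi\mapsto v(\phi\psi)$ is polynomial of degree $\le d$ for every $\phi$.

\begin{Lem}\label{lem:ft}
Every Taylor coefficient of $\Phi_K(\vec n)$ at $q_{ij}=1$ is of finite type.
\end{Lem}

\begin{proof}
We use that products of matrix entries of unipotent representations are polynomial. It suffices to treat the sums $\sum_{\mathfrak f}\ind(\mathfrak f)\,p(\mathfrak f)$, where $p$ is a monomial in the $\lk_{ij}$.

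Put the base configuration $x$ in a collar of $\partial\Sigma$, on which all mapping classes are taken to be the identity. Let $G=\pi_1(X,x)$, and fix a path $b$ in the collar from $F(x)$ to $x$. For $g\in G$, the path $bg$ defines a section for the monodromy $\phi\psi$. Every class of sections arises in this way.

We first regard $\lk_{ij}$ as a function of $(g,\psi)$. Let $x_i=\{x_{i,a}\}_a$, take $y\in\partial\Sigma$, and put $V=H_1(\Sigma\setminus x_j,x_i\cup\{y\};\Q)$. The map $\phi\psi$, followed by pushing the points along $bg$, acts on $V$ by an operator $T$. It preserves the filtration $\Q^{n_j}\subset H_1(\Sigma\setminus x_j;\Q)\subset V$, where $\Q^{n_j}$ is spanned by small loops around the points of $x_j$. On the three quotients it acts by a cyclic permutation, by $\phi_*$, and by a cyclic permutation.

Since $1-\phi_*$ is invertible, there is $\kappa\in V$ with $\partial\kappa=x_i-n_iy$ and $(T-1)\kappa\in\Q^{n_j}$. The orbit of $y$ is a meridian of $K$. So the argument of Lemma~\ref{lem:quad} shows that the sum of the coordinates of $(T-1)\kappa$ is $\pm\lk_{ij}$. Thus $\lk_{ij}$ is a polynomial of degree at most 2 in the entries of $T$, with coefficients depending only on $\phi_*$. Both $G$ and $\calI$ act unipotently on $V$. Hence $p(g,\psi)$ is a finite sum of products of a polynomial function of $g$ and a polynomial function of $\psi$.

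Choose $d$ so that these functions of $g$ kill $I^d$, where $I\subset\Q G$ is the augmentation ideal. We then need the Reidemeister trace only over the finite dimensional local algebra $R=\Q G/I^d$. The cellular chain complex over $R$ is homotopy equivalent to a minimal complex, whose underlying module is $R\otimes H_*(X;\Q)$. Each $\psi\in\calI$ induces a semilinear automorphism of this complex, well defined up to homotopy. Choosing representatives, we get an action of the free group on the set $\calI$.

This action is unipotent. Indeed, $\calI$ acts trivially on the $E_2$-term of the spectral sequence for the inclusion of $X$ in a power of $\Sigma$ (\cite{To}), so it acts unipotently on $H_*(X;\Q)$. It therefore acts unipotently on each $(I^j/I^{j+1})\otimes H_*(X;\Q)$.

The trace for $\phi\psi$ is linear in the matrix entries of $\psi$, and it is invariant under chain homotopy. So its evaluation by $p(\,\cdot\,,\psi)$ is polynomial on the free group, and hence on $\calI$. None of the degree bounds depends on $\phi$.
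\end{proof}

\subsection{The main theorems}

\begin{Thm}\label{thm:complete}
Let $K\subset Y$ and $K'\subset Y'$ be hyperbolic fibered knots in oriented integral homology spheres. If $\Phi_K(\vec n)=\Phi_{K'}(\vec n)$ for all $\vec n$, then there is an orientation preserving homeomorphism $Y\to Y'$ that takes $K$ to $K'$ or to its reverse.
\end{Thm}

By Lemma~\ref{lem:ft}, the conclusion holds whenever two such knots of the same genus share all their rational finite type invariants of fibered knots. In particular, it holds if their monodromies are conjugate modulo every term of the lower central series of $\calI$. We will deduce Theorem~\ref{thm:complete} from the following theorem.

\begin{Thm}\label{thm:rigid}
Let $(Y,L)$ and $(Y',L')$ be pseudo-Anosov open books in oriented rational homology spheres. Let $\iota:\calP\to\calP'$ be a bijection such that
\[ |\iota\gamma|=|\gamma|,\qquad \lk(\iota\gamma,\iota\eta)=\lk(\gamma,\eta)\quad(\gamma\neq\eta). \]
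Then, after reversing the second open book if necessary, $\iota$ is induced by an orientation preserving homeomorphism $\Psi:(S,B)\to(S',B')$ with $\Psi\vp=\vp'\Psi$. The suspension of $\Psi$ takes meridians of $L$ to meridians of $L'$. In particular, $(Y,L)$ and $(Y',L')$ are homeomorphic by an orientation preserving map.
\end{Thm}

\begin{Cor}\label{cor:flow}
Suppose that two transitive pseudo-Anosov flows on oriented rational homology spheres $Y,Y'$ admit a bijection $\iota$ of their closed orbits that preserves linking numbers. Then $Y\cong Y'$. More precisely, there is a finite set $L$ of closed orbits such that, up to reversing one flow, there is an orientation preserving orbit equivalence $Y\setminus L\to Y'\setminus\iota L$ that induces $\iota$ and takes meridians to meridians.
\end{Cor}

\section{\bf Proof of Theorem~\ref{thm:rigid}}

By (P2) we have $\lambda=\lambda'$. Hence $\iota$ preserves the limits $A(c)$ in \eqref{eq:area}. Choose $\omega$ so that both $\omega$ and $\omega'=\iota\omega$ are regular. We use the notation of \S\ref{ss:hom} on both sides. Note that $\Lambda'=\pm\Lambda$.

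\subsection{Recovering the homoclinic orbits}

For $\delta\in\calP$, and for a homoclinic orbit $h$ with a mark $\xi=(u,s,\tau)$, put
\[ E_\delta(\gamma)=\lk(\delta,\gamma)-\frac{|\delta|}{k}\lk(\omega,\gamma),\qquad
E_h(\gamma)=\lk([\xi],\gamma)-\frac{\tau}{k}\lk(\omega,\gamma). \]
Here $\gamma\in\calP\setminus\{\omega\}$, and $\gamma\ne\delta$ in the first formula. The function $E_h$ does not depend on the mark. We extend these functions linearly in $\gamma$.

We say that a sequence of distinct orbits $\delta_n$ has \emph{limit} $E$ if, for each $\gamma\ne\omega$, we have $E_{\delta_n}(\gamma)=E(\gamma)$ for all large $n$. This notion involves only periods and linking numbers. By \eqref{eq:class}, orbits $\delta(\xi_1,\ldots,\xi_t;m_1,\ldots,m_t)$ with all $m_i\to\infty$ have limit $\sum E_{h_i}$, where $\xi_i$ is a mark of $h_i$.

\begin{Lem}\label{lem:limit}
The functions $E_h$ are linearly independent. Every sequence that has a limit has a subsequence of the form $\delta(\xi_1,\ldots,\xi_t;m_1,\ldots,m_t)$, with fixed marks, $t\geq1$, and all $m_i\to\infty$.
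\end{Lem}

\begin{proof}
Let $h_1,\ldots,h_t$ be distinct homoclinic orbits. A point $x\in h_1$ is isolated in the compact set $\omega\cup\bigcup h_i$. By Lemma~\ref{lem:small}, there is a parallelogram around $x$ that meets this set only in $x$. Let $c$ be its cycle. Apply Lemma~\ref{lem:quad} to $\omega$ and to $\delta(\xi_i;n)$ for large $n$. We get $E_{h_1}(c)=\pm1$ and $E_{h_i}(c)=0$ for $i>1$. This proves independence.

Now let $\delta_n$ have a limit. Choose disjoint closed parallelograms $D_j$ around the points $\vp^j\omega_0$, $j\in\Z/k$. Take them so small that $D_0\subset U$ and $\vp(D_j)$ meets only $D_{j+1}$. Put $D=\bigcup D_j$. Let $c$ be the sum of their cycles, with signs chosen so that interior points count $+1$. Then $\lk(c,\omega)=k$, and Lemma~\ref{lem:quad} gives
\[ \#(\delta_n\setminus D)\le|\delta_n|-\lk(c,\delta_n)=-E_{\delta_n}(c). \]
So the number of points of $\delta_n$ outside $D$ is bounded. It is positive for large $n$, because $\omega$ is the only orbit contained in $D$.

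Pass to a subsequence along which this number is constant, these points converge, and each time gap between consecutive ones is constant or tends to infinity. At least one gap tends to infinity, since $|\delta_n|\to\infty$. Group together the points separated by constant gaps. Each group converges to points of one orbit $h_i\neq\omega$, which stays in $D$ for all large positive and negative times. Thus $h_i$ is homoclinic to $\omega$.

Between two groups, $\delta_n$ returns to $U$ every $k$ steps, and there $\vp^k$ is linear. Choose marks of the $h_i$ whose two points lie before and after the corresponding groups. Then $\delta_n$ solves \eqref{eq:close}, with all $m_i\to\infty$.
\end{proof}

It follows that the limits of sequences form the free commutative semigroup on the functions $E_h$. The bijection $\iota$ gives an isomorphism between the two semigroups, hence a bijection $h\mapsto h'$ of homoclinic orbits.

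Choose a mark $\xi=(u,s,\tau)$ for each $h$. Apply Lemma~\ref{lem:limit} to every subsequence of $\iota\delta(\xi;n)$. By independence, the resulting orbits make a single excursion, along $h'$. Comparing periods, we find that $h'$ has a mark $\xi'=(u',s',\tau)$ with the same $\tau$, and that
\begin{equation}\label{eq:single}
\iota\,\delta(\xi;n)=\delta(\xi';n)\quad\text{for all large }n.
\end{equation}
We fix these marks $\xi'$ as well.

\subsection{Recovering their coordinates}

\begin{Lem}\label{lem:asym}
Let $\xi_1,\xi_2$ be marks of distinct homoclinic orbits. Let $m_1,m_2\to\infty$ with $m_1+m_2=2n$, and put $c=\delta(\xi_1,\xi_2;m_1,m_2)-\delta(\xi_1;n)-\delta(\xi_2;n)$. Then
\[ \sigma A(c)=(u_1s_1+u_2s_2)\Lambda^{-n}-s_1u_2\Lambda^{-m_1}-s_2u_1\Lambda^{-m_2}+o\bigl(|\Lambda|^{-\min(m_1,m_2)}\bigr). \]
\end{Lem}

\begin{proof}
Put $b_1=\lfloor m_1/2\rfloor$, $a_1=n-b_1$, $a_2=m_1-b_1$ and $b_2=n-a_2$. All four numbers tend to infinity, and $a_1+b_2=m_2$. By \eqref{eq:close}, there are points
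\[ P_{ij}=\bigl(\Lambda^{-a_i}u_i(1+o(1)),\ \Lambda^{-b_j}s_j(1+o(1))\bigr)\in U \]
with $P_{ii}$ on $\delta(\xi_i;n)$ and $P_{12},P_{21}$ on $\delta(\xi_1,\xi_2;m_1,m_2)$. The point $P_{ij}$ is reached $b_j$ turns after the excursion $\xi_j$ and $a_i$ turns before the excursion $\xi_i$.

Put $T_i=\tau_i+kn$. The segment $[P_{11},P_{12}]$ stays in the convex box $U$ while it turns along $\omega$, and it is arbitrarily short during the excursion $\xi_1$. So $\vp^{T_1}$ maps it affinely onto $[P_{11},P_{21}]$. Likewise $\vp^{T_2}[P_{22},P_{21}]=[P_{22},P_{12}]$. By \eqref{eq:area}, $\sigma A(c)$ is the signed area of $P_{11}P_{21}P_{22}P_{12}$. Up to the stated error, this area is
\[ (\Lambda^{-a_2}u_2-\Lambda^{-a_1}u_1)(\Lambda^{-b_2}s_2-\Lambda^{-b_1}s_1).\qedhere \]
\end{proof}

\begin{Lem}\label{lem:coord}
After reversing the second open book if necessary, we have $\Lambda'=\Lambda$, and there is $\theta\in\R^\times$ such that the marks $\xi'$ can be chosen as $(\theta u,\theta^{-1}s,\tau)$ for all $h$.
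\end{Lem}

\begin{proof}
Take $h_1\neq h_2$. Fix an integer $j$ and the parity of $n$, so that $e=(\Lambda/\Lambda')^n=\pm1$ is fixed. By Lemma~\ref{lem:limit} and the equality of periods, along a subsequence of $n$ we have
\[ \iota\,\delta(\xi_1,\xi_2;n-j,n+j)=\delta(\xi_1',\xi_2';n-d,n+d), \]
where $d$ depends on $n$ and $n\pm d\to\infty$. Apply Lemma~\ref{lem:asym} on both sides, using \eqref{eq:single}, and multiply by $\Lambda^n$. The first side converges. The second side would be unbounded if $d$ were unbounded. So $d$ takes a constant value $d_j$ along a further subsequence, and in the limit
\begin{multline}\label{eq:key}
u_1s_1+u_2s_2-s_1u_2\Lambda^{j}-s_2u_1\Lambda^{-j}\\
=e\bigl(u_1's_1'+u_2's_2'-s_1'u_2'(\Lambda')^{d_j}-s_2'u_1'(\Lambda')^{-d_j}\bigr).
\end{multline}

Now let $j\to\infty$. Then $|d_j|\to\infty$, and we may assume that $d_j$ has constant sign. Each side of \eqref{eq:key} has exactly one unbounded term. The ratio of these two terms tends to 1, and it lies in a fixed coset of the discrete subgroup $\pm|\Lambda|^{\Z}$ of $\R^\times$. Hence the two terms are eventually equal. Cancelling them and passing to the limit, we get
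\[ u_1s_1+u_2s_2=e(u_1's_1'+u_2's_2'). \]

There are infinitely many homoclinic orbits. Applying this equation to the pairs from three of them gives $us=e\,u's'$ for every $h$. This holds for both parities of $n$, and $us\ne0$. So $\Lambda'=\Lambda$ and $us=u's'$.

Define $\alpha(h)=u'/u$ and $\beta(h)=s'/u$ in $\R^\times/\Lambda^\Z$. Then
\[ \frac{s_1'u_2'}{s_1u_2}=\frac{\alpha(h_2)}{\alpha(h_1)},\qquad \frac{s_2'u_1'}{s_1u_2}=\frac{\beta(h_2)}{\beta(h_1)}. \]
The equality of the unbounded terms says that, for every pair, $\alpha(h_1)=\alpha(h_2)$ or $\beta(h_1)=\beta(h_2)$. If $\alpha(h_1)\ne\alpha(h_2)$ for some pair, then every $h$ differs in $\alpha$ from $h_1$ or from $h_2$, and so $\beta$ is constant. Thus one of $\alpha,\beta$ is constant.

Reversing the second open book exchanges $u'$ and $s'$ and keeps $\tau$. The chart $(s',u')$ is positively oriented for the reversed surface. So we may assume that $\alpha$ is the class of a constant $\theta$. Replacing each $\xi'$ by a suitable $(\Lambda^au',\Lambda^{-a}s',\tau)$ finishes the proof.
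\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:rigid}}

Rescale the two transverse measures on $S'$ by reciprocal factors, and rotate the chart by $\pi$ if $\theta<0$. We then have $\theta=1$, and hence $\calH=\calH'$.

Let $N=W^u(\R)\cap W^s(\R)$. It is dense in $S$ and in both leaves. Its points other than $\omega_0$ correspond to the marks with $\tau=0$. So there is a bijection $\Psi:N\to N'$ that preserves the parameters on both leaves.

Give $S$ the path metric defined by $|du|+|ds|$. The distance between two points of $N$ is the infimum of the lengths of staircases joining them. By (P1), we may restrict to staircases that lie on the two leaves. Their corners belong to $N$, and their lengths are determined by $\calH$. Therefore $\Psi$ is an isometry, and it extends to a homeomorphism $\Psi:S\to S'$.

By continuity $\Psi$ preserves both parametrized leaves. Since these leaves are dense, $\Psi$ is the identity in the charts near $\omega_0$. In particular it preserves orientation. If $(u,s,1)\in\calH$ and $x=W^u(u)$, then $\vp x=W^s(s)$, so $\Psi\vp x=\vp'\Psi x$. Such points $x$ are dense, whence $\Psi\vp=\vp'\Psi$.

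Identify $M'$ with $M$ by $\Psi$, and write $\lk'$ for linking numbers in $Y'$. Let $\calD$ be the set of orbits $\delta(\xi;n)$ with $n$ so large that they avoid $B\cup B'$ and \eqref{eq:single} holds. Then $\iota$ is the identity on $\calD$. For $\eta\in\calD$, Lemma~\ref{lem:span}(1) shows that
\begin{equation}\label{eq:forms}
\lk(\eta,\cdot)=\lk'(\eta,\cdot)\quad\text{on }H_1(M\setminus(B\cup B'\cup\eta);\Q).
\end{equation}

Let $x$ be an orbit in $B'$, and let $K'$ be the corresponding component of $L'$. By Lemma~\ref{lem:span}(1), there is $\eta\in\calD$ with $\lk'(\eta,K')\neq0$. On the boundary of a thin tube around $x$, let $a$ be the meridian of $L$ if $x\subset B$, and the boundary slope of the fiber otherwise. In both cases $\lk(\eta,a)=0$. In a tubular neighborhood of $K'$ in $Y'$, the curve $a$ is homologous to $mK'$ for some $m$. By \eqref{eq:forms}, $m=0$, so $a$ is a meridian of $K'$. The slope of the fiber is not a meridian, so $x\subset B$ and the two meridians agree. By symmetry $B=B'$, and we may identify $Y'$ with $Y$.

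Finally, let $\gamma\in\calP\setminus\{\omega\}$. The forms $\lk(\gamma,\cdot)$ and $\lk(\iota\gamma,\cdot)$ agree on $\calD\setminus\{\gamma,\iota\gamma\}$, hence on $H_1(M\setminus(B\cup\gamma\cup\iota\gamma);\Q)$. Evaluating on a meridian of $\gamma$ gives $\iota\gamma=\gamma$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
We use two known facts about a transitive pseudo-Anosov flow.
\begin{enumerate}
\item It has a Birkhoff section, and the return map to any connected Birkhoff section is pseudo-Anosov (\cite{Fr2,Br}).
\item Blow up a finite set $L$ of closed orbits to boundary tori, and suppose that no closed orbit of the resulting flow is rationally null-homologous. Then the classes of cross sections are the integral classes in the interior of the cone of classes that are nonnegative on all closed orbits outside $L$.
\end{enumerate}
The second fact is Fried's criterion \cite{Fr1}, combined with a Markov partition. The homology directions are spanned by finitely many closed orbits, and those on the boundary tori are limits of directions of interior closed orbits.

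Let $L$ contain the boundary of a Birkhoff section in $Y$. By Lemma~\ref{lem:span}, we can enlarge $L$ so that each component has nonzero linking number with some other component. Identify $H^1(Y\setminus L;\R)$ with $\R^L$ by $c\mapsto\lk(c,\cdot)$, and do the same for $\iota L$. Then $\iota$ identifies the two cones.

Choose a class $c$ of a cross section in $Y$ with all coordinates nonzero. In $Y'$, the interior closed orbits link $\iota c$ positively, and each boundary orbit links another component of $\iota L$. So none of them is null-homologous, and a positive multiple of $\iota c$ is the class of a cross section as well.

We obtain two pseudo-Anosov open books whose periods are proportional under $\iota$. On each side the periods have greatest common divisor 1 by (P2), so they are equal. Theorem~\ref{thm:rigid} now applies.
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:complete}}

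We have to extract a bijection of orbits from the signed counts. There are two difficulties: fixed points on the boundary of $\overline X$, and cancellation between different tuples.

\subsection{Fixed points on the boundary}

For distinct $\gamma,\eta\in\calP$, put $\ell(\gamma,\eta)=\lk(\gamma,\eta)/(|\gamma||\eta|)$. Let $\ind(\gamma)$ be the index of $\vp^{|\gamma|}$ at a point of $\gamma$. It equals $1-p$ if $\gamma$ has $p\geq2$ prongs and $\vp^{|\gamma|}$ fixes them, and it equals $1$ otherwise. In particular it is never zero.

Fix $\vec n$ with $r\geq3$, and let $(\ell_{ij})_{i\neq j}$ be a symmetric matrix with $n_in_j\ell_{ij}\in\Z$. We call it \emph{separated} if no row is constant and any two rows $i,j$ differ in a column other than $i,j$. A \emph{realization} is an injection $\alpha:\{1,\ldots,r\}\to\calP$ such that $|\alpha(i)|$ divides $n_i$ and $\ell(\alpha(i),\alpha(j))=\ell_{ij}$.

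\begin{Lem}\label{lem:local}
Let $(\ell_{ij})$ be separated, and let $C$ be the coefficient of $\prod_{i<j} q_{ij}^{n_in_j\ell_{ij}}$ in $\Phi_K(\vec n)$.
\begin{enumerate}
\item If $C\neq0$, then there is a realization.
\item If every realization satisfies $|\alpha(i)|=n_i$ for all $i$, then
\[ C=n_1\cdots n_r\sum_\alpha\prod_i\ind(\alpha(i)). \]
\end{enumerate}
\end{Lem}

\begin{proof}
We first smooth $\vp$ by slowing it down, as in \cite{GeK}. Near a singular point or $*$, the map $\vp$ is an isometry composed with the time-one map of the vector field $(\log\lambda)(u\partial_u-s\partial_s)$. Multiply this field by a radial function with values in $[0,1]$ that is flat at the center, positive elsewhere, and equal to 1 outside radius $\ve$. The resulting map $f$ is smooth in the uniformizing coordinates.

Put $n=\max n_i$. An orbit of $f$ of period at most $n$ that enters the modified region stays within distance $\lambda^{n+1}\ve$ of the centers. Unless it consists of centers, $|u|$ strictly increases or $|s|$ strictly decreases along it, which is impossible. So for small $\ve$, the maps $f$ and $\vp$ have the same orbits of period at most $n$. They are isotopic relative to these orbits, and the indices agree. We compute $\Phi_K(\vec n)$ with $f$.

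A fixed point of $F$ on $\overline X$ projects to orbits $\gamma_1,\ldots,\gamma_r\in\calP\cup\{*\}$, possibly with repetitions, such that $|\gamma_i|$ divides $n_i$. We claim that $\ell$ extends to the diagonal and to $*$, with $\ell(*,\gamma)$ independent of $\gamma\in\calP$, in such a way that every fixed point satisfies
\begin{equation}\label{eq:boundary}
\lk_{ij}=n_in_j\,\ell(\gamma_i,\gamma_j).
\end{equation}
This is clear when $\gamma_i,\gamma_j$ are distinct elements of $\calP$.

Suppose that $\gamma_i=\gamma_j=\gamma\in\calP$. The two components are closed braids in a thin tube around $\gamma$. Their linking number is the total winding, relative to the Seifert framing, of the $n_in_j/|\gamma|^2$ directions from a strand of one to a strand of the other. These directions are periodic points of the linearized return map on the circle of directions. So the total winding is $n_in_j\rho_\gamma/|\gamma|^2$, where $\rho_\gamma$ is the real rotation number of that map.

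In the same way, a component near $*$ has class $n_i(\mathsf m+\rho_*\mathsf l)$ in a collar of $K$, where $\mathsf m,\mathsf l$ are the meridian and the longitude, and $\rho_*$ is a constant. Its linking number with a component away from $*$ is $n_in_j\rho_*$. For two components near $*$, the preceding computation applies in the tube around $*$ in $M$. Their linking number in $Y$ differs from that winding number by a fixed bilinear function of their classes in the collar. So it is again a constant times $n_in_j$. This proves \eqref{eq:boundary}.

Now consider a fixed point that has the given monomial. If $\gamma_i=\gamma_j$, then rows $i$ and $j$ agree outside columns $i,j$, by \eqref{eq:boundary}. So the $\gamma_i$ are distinct. If $\gamma_i=*$, then row $i$ is constant. Thus $i\mapsto\gamma_i$ is a realization, which proves (1).

Under the hypothesis of (2), all these fixed points lie in $X$ and are isolated. Each realization gives $n_1\cdots n_r$ of them, one for each choice of base points. The index of each is $\prod_i\ind(\alpha(i))$, by multiplicativity and commutativity of the index.
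\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:complete}}

Let $\calP_N$ be the finite set of orbits of period at most $N$. Take $N$ so large that $\calP_N$ and $\calP'_N$ contain all the singular orbits and have at least three elements each.

For $\eta\notin\calP_N$, the index $\ind(\eta)=\pm1$ is determined by whether the unstable line field is orientable along $\eta$. This depends only on the mod 2 homology class of $\eta$ in the complement of $K$ and the singular orbits. Since $Y$ is an integral homology sphere, $\ind(\eta)$ is therefore determined by the \emph{parity vector}
\[ \bigl(|\eta|,\ (\lk(\eta,\gamma))_{\gamma\in\calP_N}\bigr)\bmod2. \]

Put $V(\eta)=\{\ell(\eta,\gamma)\mid\gamma\in\calP_N\}$. We construct an infinite sequence of orbits $\eta_a\notin\calP_N$ with the following properties.
\begin{enumerate}
\item The numbers $\ell(\eta_a,\gamma)$, for all $a$ and all $\gamma\in\calP_N$, are distinct from each other and from all $\ell(\gamma,\gamma')$ with $\gamma\ne\gamma'$ in $\calP_N$.
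\item $\eta_a$ has the least period among the orbits $\eta\notin\calP_N$ with $V(\eta)=V(\eta_a)$.
\end{enumerate}
At each step, (1) asks that finitely many linear forms be nonzero on $\eta_a$. These forms have the shape $\lk(\gamma,\cdot)/|\gamma|-\lk(\gamma',\cdot)/|\gamma'|$ or $\lk(\gamma,\cdot)/|\gamma|-t\,\lk(K,\cdot)$, and each is nonzero on a meridian of $\gamma$. So Lemma~\ref{lem:span}(2), with a base orbit outside $\calP_N$, gives such an orbit. We then replace it by one that satisfies (2), which does not affect (1).

Two terms of the sequence have the same parity vector; call them $\eta_1,\eta_2$. Consider the tuple $\calP_N\cup\{\eta_1,\eta_2\}$, with its own periods $\vec n$ and its own matrix $\ell$. This matrix is separated by (1).

Let $\alpha$ be a realization of it in $\calP$. Since $\alpha$ is injective and does not increase periods, it permutes $\calP_N$ and preserves the periods there. It follows that $\alpha\eta_a\notin\calP_N$ and $V(\alpha\eta_a)=V(\eta_a)$. By (2), $|\alpha\eta_a|=|\eta_a|$. Hence $\lk(\alpha\eta_a,\alpha\gamma)=\lk(\eta_a,\gamma)$ for $\gamma\in\calP_N$. So $\alpha\eta_1$ and $\alpha\eta_2$ again have equal parity vectors, and $\ind(\alpha\eta_1)\,\ind(\alpha\eta_2)=1$.

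Thus every realization contributes the same nonzero number $\prod_{\gamma\in\calP_N}\ind(\gamma)$ to the sum in Lemma~\ref{lem:local}(2). The identity is a realization, so the coefficient $C$ is not zero.

Since $\Phi_{K'}(\vec n)=\Phi_K(\vec n)$, Lemma~\ref{lem:local}(1) gives a realization in $\calP'$. It restricts to an injection $\iota_N:\calP_N\to\calP'_N$ that preserves $\ell$ and does not increase periods. By symmetry, there is also such an injection in the other direction. So both are bijections. Comparing the sums of the periods shows that $\iota_N$ preserves periods, and hence it preserves linking numbers.

For each large $N$, the bijections $\calP_N\to\calP'_N$ that preserve periods and linking numbers form a nonempty finite set. These sets form an inverse system under restriction. Its limit is nonempty, and an element of it is a bijection $\iota:\calP\to\calP'$ as in Theorem~\ref{thm:rigid}. That theorem gives the required homeomorphism. \qed

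\end{document}
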